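\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Mp}{\mathcal M^+}
\newcommand{\Mm}{\mathcal M^-}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Optimal gradient regularity in the plane]{Homogeneous solutions in a quadrant and optimal gradient regularity for planar elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, for every ellipticity ratio, the best H\"older exponent in Krylov's boundary gradient estimate for planar elliptic equations in nondivergence form. It is the homogeneity of the gradient of the positive solution of Pucci's maximal equation in a quadrant. When the ellipticity ratio is close to one, we prove that the same number is the best exponent in the interior estimate of Morrey and Nirenberg, as conjectured by Baernstein and Kovalev. Sharp Liouville theorems follow.
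\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with the best possible H\"older exponent for the gradient of solutions of
\begin{equation}\label{lin}
\tr\big(A(z)D^2u\big)=0,\qquad \lambda I\le A(z)\le \Lambda I,\qquad z=(x,y)\in\R^2,
\end{equation}
where $A$ is symmetric and merely measurable. Solutions belong to $W^{2,2}_{\rm loc}$, and $\omega=\Lambda/\lambda>1$ is the ellipticity ratio.

Pucci's operators $\Mp(M)$ and $\Mm(M)=-\Mp(-M)$ are the maximum and the minimum of $\tr(AM)$ over $\lambda I\le A\le\Lambda I$, see \cite{CC}. Let $\mu_1\ge\mu_2$ be the eigenvalues of a symmetric $2\times2$ matrix $M$, and put
$$
d(M)=\mu_1-\mu_2,\qquad k=\frac{\omega-1}{\omega+1}.
$$
Then $\Mp(M)\ge0$ if and only if $\omega\mu_1+\mu_2\ge0$. Hence a solution of \eqref{lin} satisfies $\Mm(D^2u)\le0\le\Mp(D^2u)$, that is,
\begin{equation}\label{cone}
|\Delta u|\le k\,d(D^2u).
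\end{equation}

Morrey \cite{Mo} and Nirenberg \cite{N} proved that $\nabla u$ is locally H\"older continuous, and the theory of quasiregular maps yields the exponent $1/\omega$. Krylov \cite{K} proved, in any dimension, that the normal derivative is H\"older continuous on a flat boundary where $u$ vanishes; see \cite{SS} for viscosity solutions.

For planar equations in divergence form, the optimal H\"older exponent has been known since the work of Piccinini and Spagnolo \cite{PS}. For \eqref{lin}, Baernstein and Kovalev \cite{BK} showed that $1/\omega$ is not optimal, and conjectured that the optimal exponent is the one given by the worst homogeneous solution. Their lower bound was recently improved by Hou and Zhu \cite{HZ}, and the problem is recorded as open in \cite{G}. We know of no published result giving the optimal exponent, in the interior or at the boundary, for any $\omega>1$.

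Homogeneous solutions of Pucci's equations in cones were studied in \cite{O,Mi,ASS}, and Leoni \cite{L} computed them explicitly in the plane. By her formulas, the positive solution $U$ of $\Mp(D^2U)=0$ in a quadrant, vanishing on the two sides, has degree $\beta=1+\alpha$, where $\alpha=\alpha(\omega)\in(0,1)$ solves
\begin{equation}\label{alpha}
\arctan\frac1{\sqrt\omega}+\frac{1-\alpha}{\sqrt{(\alpha+1/\omega)(\alpha+\omega)}}\,
\arctan\sqrt{\frac{\alpha+\omega}{\omega\alpha+1}}=\frac\pi4 .
\end{equation}
This is the conjectured exponent. The function $U$, extended to the plane by odd reflections, solves an equation \eqref{lin}. So no exponent larger than $\alpha(\omega)$ is possible in either estimate.

We show that this single solution governs the regularity of all the others. At the boundary the answer is complete: \emph{for every $\omega>1$, Krylov's estimate holds with exponent exactly $\alpha(\omega)$}, see Theorem \ref{bdry}. In particular, for every $\omega$ the conjectured regularity holds at the points of any open segment on which a solution is affine.

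In the interior, \emph{the conjecture of Baernstein and Kovalev is true, with the endpoint exponent, for $1<\omega\le\omega_0$}, where $\omega_0>1$ is an absolute constant, see Theorem \ref{int}. We do not compute $\omega_0$, and we do not settle the interior conjecture for larger $\omega$. There we prove $C^{1,\gamma}$ regularity for all $\gamma<\alpha_0(\omega)$, with an explicit $\alpha_0$ such that $\alpha_0/\alpha\to1$ as $\omega\to\infty$, see Theorem \ref{all}. The remaining gap is small. For $\omega=2,\,4,\,10$, the approximate values of $\alpha_0$ are $0.615,\,0.380,\,0.197$, and those of $\alpha$ are $0.641,\,0.403,\,0.207$.

The boundary theorem rests on a symmetrization: the function
$$
(a,y)\mapsto\sup_x\,\big[u(x+a,y)-u(x-a,y)\big]
$$
behaves as a subsolution of $\Mp=0$ in a quadrant, although the coefficients at the two points are unrelated. The argument is in the tradition of doubling of variables \cite{IL}, of the convex envelope method \cite{ALL}, of the modulus of continuity estimates in \cite{AC}, and of Baernstein's star function \cite{B}. The interior theorem uses a different tool, an almost monotonicity formula for the flux of $u$ against the adjoint solution associated with $U$.

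Section 2 collects the properties of $U$. Sections 3 and 4 treat boundary and interior regularity. Section 5 contains applications to curved domains and to Liouville theorems. We normalize $\lambda=1$ and $\Lambda=\omega$ throughout.

\section{The homogeneous solution in a quadrant}

The left side of \eqref{alpha} decreases strictly on $[0,1]$, from $\pi/2$ to a value less than $\pi/4$. Thus $\alpha(\omega)$ is well defined. By the implicit function theorem it is smooth up to $\omega=1$, with $\alpha(1)=1$. Also $\omega\alpha(\omega)\to3$ as $\omega\to\infty$.

Put $\delta=2\arctan(1/\sqrt\omega)$. We will use the following geometric form of the condition $\omega\mu_1+\mu_2\ge0$. If $\mu_2<0$, then
\begin{equation}\label{angle}
\Mp(M)\ge0\iff \text{the double cone }\{p: Mp\cdot p\ge0\}\text{ has opening at least }\delta .
\end{equation}

Let $(r,\theta)$ be the usual polar coordinates and $\mathcal Q=\{x>0,\ y>0\}$. With $B=\frac{\alpha+\omega}{\omega\alpha+1}$ and $\xi\in[-1,1]$, define
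\begin{gather*}
\sigma(\xi)=\frac{(1-\alpha)\arctan(\sqrt B\,\xi)}{\sqrt{(\alpha+1/\omega)(\alpha+\omega)}},\qquad
\theta=\frac\pi4+\arctan\frac{\xi}{\sqrt\omega}+\sigma(\xi),\\
W=\frac{(1+B\xi^2)^{(\beta-2)/2}}{(1+\xi^2/\omega)^{\beta/2}},\qquad
\psi(\theta)=(1-\xi^2)\,W,\qquad U=r^\beta\psi(\theta).
\end{gather*}
By \eqref{alpha}, $\xi\mapsto\theta$ is a diffeomorphism onto $[0,\pi/2]$. Up to a rotation and a change of sign, $U$ is the solution $v_{\beta^+}$ of \cite[Theorem 2.4]{L} with half-opening $\pi/4$. The function $\psi$ depends smoothly on $(\omega,\theta)$ up to $\omega=1$, where it equals $\sin2\theta$.

\begin{lemma}\label{U}
The function $U$ is symmetric in $x$ and $y$, and in $\mathcal Q$ it satisfies
$$
\Mp(D^2U)=0,\qquad U_{xx}<0,\qquad 0<U\le C\,xy\,r^{\beta-2},\qquad |\nabla U|\ge c\,r^{\beta-1},
$$
with $c,C>0$ depending on $\omega$. Its extension $\bar U$ to $\R^2$, odd in $x$ and in $y$, solves an equation \eqref{lin}, and $\bar U_y(x,0)=\psi'(0)\,|x|^{\alpha-1}x$ with $\psi'(0)>0$.
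\end{lemma}

\begin{proof}
Differentiation gives
\begin{gather*}
\frac{d\theta}{d\xi}=\frac{\sqrt\omega\,(1+\omega)(1+\xi^2)}{(\omega+\xi^2)\big(\omega\alpha+1+(\alpha+\omega)\xi^2\big)},\\
\psi'=-\beta\,\frac{\omega+1}{\sqrt\omega}\,W\xi,\qquad
\psi''=-\beta W\Big(\omega\alpha+1-\frac{\alpha+\omega}{\omega}\,\xi^2\Big).
\end{gather*}
So $\psi$ is symmetric about $\pi/4$, positive in $(0,\pi/2)$, and has simple zeros at the endpoints. This gives the symmetry of $U$ and the bounds on $U$ and $\nabla U$.

In the polar frame,
$$
r^{2-\beta}D^2U=\begin{pmatrix}\alpha\beta\psi&\alpha\psi'\\ \alpha\psi'&\psi''+\beta\psi\end{pmatrix}
=\alpha\beta W\Big(1+\frac{\xi^2}\omega\Big)\big(e\otimes e-\omega\,e^\perp\otimes e^\perp\big),
$$
where $e$ is the unit vector parallel to $(1,-\xi/\sqrt\omega)$. Hence $\Mp(D^2U)=0$.

The vector $e$ makes the angle $\pi/4+\sigma(\xi)$ with the $x$-axis, and in $\mathcal Q$ we have $|\sigma(\xi)|<\sigma(1)=\pi/4-\delta/2$. The form $D^2U$ is nonnegative only in the directions within $\delta/2$ of $\pm e$. These do not include the $x$-axis, so $U_{xx}<0$.

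Finally, $\bar U\in W^{2,2}_{\rm loc}(\R^2)$ because $\beta>1$. It solves \eqref{lin} with $A=\omega\,e\otimes e+e^\perp\otimes e^\perp$ in $\mathcal Q$, extended by reflections.
\end{proof}

\section{Regularity at the boundary}

For a symmetric matrix $X$ we write $X[s,t]=X_{11}s^2+2X_{12}st+X_{22}t^2$. The symmetrization depends on the following algebraic fact.

\begin{lemma}\label{alg}
Let $X_1,X_2,Z$ be symmetric $2\times2$ matrices with $Z_{11}<0$ and
\begin{equation}\label{hyp}
X_1[s_1,t]+X_2[s_2,t]\le 2Z\Big[\frac{s_1+s_2}2,\,t\Big]\qquad\text{for all }s_1,s_2,t\in\R .
\end{equation}
If $F\ge0$ and $\Mp(X_i)\ge-F$ for $i=1,2$, then $\Mp(Z)\ge-\omega F$.
\end{lemma}

\begin{proof}
Adding ${\rm diag}(0,F)$ to the three matrices preserves \eqref{hyp}, and increases $\Mp$ by an amount between $F$ and $\omega F$. So we may assume $F=0$. Taking $t=0$ and one $s_i=0$ in \eqref{hyp}, we see that $(X_1)_{11}$ and $(X_2)_{11}$ are negative.

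If $X_{11}<0$, the set $I(X)=\{s: X[s,1]\ge0\}$ is empty or a compact interval $[c-\ell,c+\ell]$. By \eqref{angle}, $\Mp(X)\ge0$ exactly when it is nonempty and
$$
\arctan(c+\ell)-\arctan(c-\ell)\ge\delta.
$$
Taking cotangents, this reads $1+c^2-\ell^2\le2\ell\cot\delta$, that is,
\begin{equation}\label{convex}
\ell\ \ge\ \sqrt{c^2+(\sin\delta)^{-2}}-\cot\delta .
\end{equation}
The set of pairs $(c,\ell)$ satisfying \eqref{convex} is convex. Therefore the interval $\frac12\big(I(X_1)+I(X_2)\big)$ satisfies \eqref{convex}. By \eqref{hyp} this interval is contained in $I(Z)$, so $\Mp(Z)\ge0$.
\end{proof}

\begin{theorem}\label{bdry}
Let $\omega>1$, $\alpha=\alpha(\omega)$, $T=(-1,1)\times(0,1)$ and $F\ge0$. Let $u\in C(\overline T)$ satisfy, in the viscosity sense,
$$
\Mp(D^2u)\ge-F,\quad \Mm(D^2u)\le F\quad\text{in }T,\qquad u(x,0)=0\quad\text{for }|x|\le1 .
$$
Then $g(x)=u_y(x,0)$ exists for $|x|\le1/2$. With $N=\sup_T|u|+F$ and $C=C(\omega)$,
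$$
|g(x)|\le CN,\qquad |g(x)-g(x')|\le CN|x-x'|^\alpha,\qquad |u(x,y)-g(x)y|\le CNy^{1+\alpha}
$$
for $|x|,|x'|\le1/2$ and $0\le y\le1$. The exponent $\alpha$ cannot be increased, even for solutions of \eqref{lin}.
\end{theorem}

\begin{proof}
The last assertion follows by taking $u=\bar U$. For the rest we may assume $N\le1$. The hypotheses are invariant under $u\mapsto-u$ and $x\mapsto-x$. Put $h=1/8$.

For $|x_0|\le7/8$, compare $\pm u$ with $64(x-x_0)^2+(64\omega+1)\,y(2-y)$ in $(x_0-h,x_0+h)\times(0,1)$. This gives
\begin{equation}\label{lip}
|u(x_0,y)|\le C_0\,y\qquad\text{for }|x_0|\le7/8 .
\end{equation}

\emph{Step 1: a strict supersolution.} On $[0,h]^2$ let $\phi=\Theta(U)$, where $\Theta(s)=s-c_0s^{2/\beta}$. Since $2/\beta>1$, we can fix $c_0>0$ so small that $\Theta'(U)\ge1/2$. Then $0\le\phi\le U$, and in the open square
$$
D^2\phi=\Theta'(U)D^2U+\Theta''(U)\nabla U\otimes\nabla U .
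$$
By Lemma \ref{U} and $2/\beta<2$, the quantity $-\Theta''(U)|\nabla U|^2$, a positive multiple of $U^{2/\beta-2}|\nabla U|^2$, is bounded below by some $c_1>0$. Since $\Mp$ is subadditive,
\begin{equation}\label{phi}
\Mp(D^2\phi)\le-c_1,\qquad \phi_{xx}<0\qquad\text{in }(0,h)^2 .
\end{equation}

\emph{Step 2: comparison of two points.} We claim that
\begin{equation}\label{two}
|u(x,y)-u(x',y)|\le Cy\,(|x-x'|+y)^\alpha\qquad\text{for }|x|,|x'|\le3/4,\ \ 0\le y\le1 .
\end{equation}
Fix $|x_0|\le3/4$. Put $q(s,y)=y(s^2+y)$, $L=2C_0/h^2$, and
$$
u_1(s,y)=u(x_0+s,y)-Lq(s,y),\qquad u_2(s,y)=-u(x_0-s,y)-Lq(s,y).
$$
For $|s|<h$ and $0<y<h$ we have $\Mp(D^2u_i)\ge-F_1$, with $F_1=F_1(\omega)$. Choose $K>\omega F_1/c_1$ and consider
$$
\Phi(s_1,s_2,y)=u_1(s_1,y)+u_2(s_2,y)-2K\phi\Big(\frac{s_1+s_2}2,\,y\Big)
$$
on the compact set $\{|s_i|\le h,\ s_1+s_2\ge0,\ 0\le y\le h\}$.

We have $\Phi\le0$ on the boundary of this set. Indeed, where $y=0$ or $s_1+s_2=0$, the two values of $u$ cancel. Where $y=h$ or some $|s_i|=h$, one of the terms $Lq(s_i,y)$ is at least $2C_0y$, and \eqref{lip} applies.

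Suppose that $\max\Phi>0$. All maximum points of $\Phi$ are then interior. Consequently, for small $\eta>0$, the function
$$
u_1(s_1,y_1)+u_2(s_2,y_2)-\Psi,\qquad
\Psi=2K\phi\Big(\frac{s_1+s_2}2,\frac{y_1+y_2}2\Big)+\frac{(y_1-y_2)^2}\eta,
$$
has an interior maximum point. Fix such an $\eta$. At this point let $\mathcal B=D^2\Psi$ and $Y=KD^2\phi$.

By the theorem on sums \cite[Theorem 3.2]{CIL}, for each $\kappa>0$ there are matrices $X_i$ in the closed second order superjets of $u_i$ such that ${\rm diag}(X_1,X_2)\le\mathcal B+\kappa\mathcal B^2$. In particular $\Mp(X_i)\ge-F_1$. The Hessian of the last term of $\Psi$ annihilates the vectors $((s_1,t),(s_2,t))$. Testing the matrix inequality on these vectors, we obtain \eqref{hyp} with $Z=Y+\kappa Y^2$.

For small $\kappa$ we have $Z_{11}<0$ by \eqref{phi}, so Lemma \ref{alg} gives $\Mp(Z)\ge-\omega F_1$. Letting $\kappa\to0$ yields $-Kc_1\ge-\omega F_1$, contrary to the choice of $K$.

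Thus $\Phi\le0$. Taking $s_1=s_2=a$, we get for $0\le a,y\le h$
$$
u(x_0+a,y)-u(x_0-a,y)\le2KU(a,y)+2Lq(a,y)\le Cy\,(a+y)^\alpha .
$$
The same holds for $-u$. If $a>h$ or $y>h$, then \eqref{two} follows from \eqref{lip}. The claim is proved.

\emph{Step 3: the normal direction.} Fix $|x_0|\le1/2$ and $0<\rho\le1/(4\sqrt\omega)$. Put
$$
l(y)=\frac{u(x_0,\rho)}\rho\,y,\qquad E=\max_{0\le y\le\rho}|u(x_0,y)-l(y)| .
$$
Consider the box $|x-x_0|<\sqrt\omega\rho$, $0<y<\rho$. By \eqref{two}, $|u-l|\le C_1\rho^\beta$ on its horizontal sides, and $|u-l|\le E+C_1\rho^\beta$ on its vertical sides. The function
$$
b=C_1\rho^\beta+\frac{E(x-x_0)^2}{\omega\rho^2}+\Big(\frac E{\rho^2}+1\Big)y(\rho-y)
$$
satisfies $\Mp(D^2b)=-2$, so $|u-l|\le b$ in the box. At $x=x_0$ this gives $E\le C_1\rho^\beta+E/4+\rho^2/4$. Hence $E\le C\rho^\beta$, and therefore
$$
\Big|\frac{u(x_0,y)}y-\frac{u(x_0,\rho)}\rho\Big|\le C\rho^\alpha\qquad\text{for }\rho/2\le y\le\rho .
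$$
Summing over dyadic scales, we find that $g(x_0)=\lim_{y\to0}u(x_0,y)/y$ exists and that $|u(x_0,y)-g(x_0)y|\le Cy^{1+\alpha}$ for $y\le1/(4\sqrt\omega)$. The bound on $|g|$, and the case of larger $y$, follow from \eqref{lip}. Dividing \eqref{two} by $y$ and letting $y\to0$ gives the H\"older bound on $g$.
\end{proof}

\section{Interior regularity}

In proving interior estimates for \eqref{lin} we may assume that $A$ and $u$ are smooth. Indeed, let $A_j$ be mollifications of $A$, and solve $\tr(A_jD^2u_j)=0$ in a slightly smaller disc with boundary values $u$. Then $\tr(A_jD^2(u-u_j))\to0$ in $L^2$, so $u_j\to u$ uniformly by Aleksandrov's maximum principle.

After a translation and a dilation, we consider a smooth solution in $B_2$ with $|u|\le1$. By the Morrey--Nirenberg estimate \cite[Theorem 12.4]{GT}, $|\nabla u|\le C$ in $B_1$. Fix a smooth cutoff function $\zeta$, equal to $1$ in $B_{1/2}$ and supported in $B_1$, with $0\le\zeta\le1$. Set
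$$
\tilde u=\zeta\,\big(u-u(0)-\nabla u(0)\cdot z\big).
$$
Then $\tilde u$ vanishes to second order at the origin, and \eqref{cone} gives
\begin{equation}\label{cut}
|\Delta\tilde u|\le k\,d(D^2\tilde u)+C\,{\bf 1}_{B_1\setminus B_{1/2}} .
\end{equation}
We work on the cylinder $\R\times(\R/2\pi\mathbb Z)$, with coordinates $t=\log r$ and $\theta$.

\subsection{A bound for every ellipticity ratio}

The function
$$
\Upsilon(\gamma)=\frac\gamma{(1-\gamma)^2}-\frac{3\gamma}{(3+\gamma)^2}
$$
increases from $0$ to $\infty$ on $(0,1)$. Define $\alpha_0(\omega)$ by $\Upsilon(\alpha_0)=2\omega/(\omega-1)^2$. Then $\omega\alpha_0\to3$ as $\omega\to\infty$.

\begin{theorem}\label{all}
If $\omega>1$ and $0<\gamma<\alpha_0(\omega)$, every bounded solution of \eqref{lin} in $B_1$ satisfies $\|u\|_{C^{1,\gamma}(B_{1/2})}\le C(\omega,\gamma)\sup_{B_1}|u|$.
\end{theorem}

\begin{proof}
Let $b=1+\gamma$, and let $\|\cdot\|$ be the norm of $L^2(r^{-2\gamma}dz)$. The function $r^{-b}\tilde u$ belongs to $H^2$ of the cylinder. Its Fourier decomposition writes $\tilde u$ as a superposition of the functions $r^pe^{ij\theta}$, with $p=b+i\nu$, $\nu\in\R$ and $j\in\mathbb Z$.

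On these functions $\Delta$ has symbol $(p-j)(p+j)$, and $(\partial_x\pm i\partial_y)^2$ has symbol $(p\mp j)(p\mp j-2)$. Since $\tilde u$ is real, $d(D^2\tilde u)=|(\partial_x\pm i\partial_y)^2\tilde u|$ for both signs. Averaging over the two signs, Plancherel's theorem gives $\|d(D^2\tilde u)\|\le\mathcal K\|\Delta\tilde u\|$, where
\begin{align*}
\mathcal K^2&=\sup_{j\ge0,\ \nu}\ \frac12\Big(\frac{|p+j-2|^2}{|p-j|^2}+\frac{|p-j-2|^2}{|p+j|^2}\Big)\\
&=1+2\gamma\sup_{j\ge0,\ \nu}\Big(\frac{j-1}{(j-b)^2+\nu^2}-\frac{j+1}{(j+b)^2+\nu^2}\Big).
\end{align*}
The last bracket is negative for $j=0,1$. For $j\ge2$ it decreases in $\nu^2$ wherever it is positive. At $\nu=0$ its derivative in $j\ge2$ is
$$
-\frac{j-1+\gamma}{(j-1-\gamma)^3}+\frac{j+1-\gamma}{(j+1+\gamma)^3}<0 .
$$
So the supremum is attained at $j=2$, $\nu=0$, and $\mathcal K^2=1+2\Upsilon(\gamma)<k^{-2}$.

Now \eqref{cut} gives $\|\Delta\tilde u\|\le k\mathcal K\|\Delta\tilde u\|+C$. Hence $\int_{B_{1/2}}r^{-2\gamma}|D^2u|^2\le C$. Since the center is arbitrary, Morrey's Dirichlet growth lemma concludes the proof.
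\end{proof}

\subsection{The optimal exponent}

In this subsection $\eps=\omega-1$ is small, and $c,C$ denote positive absolute constants. Note that $k\le\eps$ and $|\beta-2|\le C\eps$. We put
$$
\varphi(t)=\frac1{\cosh(t/2)},\qquad \varrho(\theta)=|\sin2\theta|,\qquad \av f=\iint\varphi\,\varrho\,f\,dt\,d\theta .
$$
For functions on the cylinder we write $|w|_1=|w|+|\nabla w|$ and $|w|_2=|w|_1+|\nabla^2w|$, with derivatives taken in $(t,\theta)$. Let
$$
Pw=w_{tt}+4w_t+w_{\theta\theta}+4w,\qquad \Pi(w)=\iint\varphi\,(w_t+4w)\,e^{2i\theta}.
$$
The operator $P$ is the Laplacian acting on $r^2w$. The functional $\Pi$ detects its bounded kernel, which corresponds to the harmonic quadratic forms.

\begin{lemma}\label{const}
Let $w\in W^{2,\infty}$ on the cylinder. Then
\begin{equation}\label{c3}
\iint\varphi|w|_1^3+\av{|w|_2^3}\le C\big(\av{|Pw|^3}+|\Pi(w)|^3\big).
\end{equation}
If $Pw=g+\partial_tG$ with $g$ and $G$ bounded, then
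\begin{equation}\label{c2}
\iint\varphi|w|_1^2\le C\Big(\int\varphi\,\|g(t)\|_{L^1_\theta}^2\,dt+\iint\varphi\,G^2+|\Pi(w)|^2\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\|\cdot\|_p$ be the norm of $L^p(\varphi\,dt)$, for $p=2,3$. If $a\in\R$ and $|a|\ge1$, the bounded solution of $f'+af=h$ is the convolution of $h$ with a one-sided exponential. Since $\varphi(t)\le e^{|t-s|/2}\varphi(s)$, Young's inequality gives $|a|\,\|f\|_p+\|f'\|_p\le C\|h\|_p$.

The Fourier coefficients in $\theta$ satisfy
$$
(\partial_t+2+|j|)(\partial_t+2-|j|)\,w_j=g_j+G_j' .
$$
For $|j|\ne2$, two applications of the preceding estimate give
\begin{equation}\label{modes}
(1+|j|)\|w_j\|_p+\|w_j'\|_p\le C\Big(\frac{\|g_j\|_p}{1+|j|}+\|G_j\|_p\Big).
\end{equation}
For $|j|=2$, one application bounds $\|w_j'\|_p$. Moreover $|\int\varphi w_j|\le C(|\Pi(w)|+\|w_j'\|_p)$. By the Poincar\'e inequality for the exponential weight $\varphi$, \eqref{modes} holds also for $|j|=2$, with $C|\Pi(w)|$ added on the right. As $|g_j(t)|\le\|g(t)\|_{L^1_\theta}$, Parseval's identity gives \eqref{c2}.

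For \eqref{c3} take $g=Pw$ and $G=0$. Since $\varrho^{-1/2}$ is integrable, $\|g(t)\|^3_{L^1_\theta}\le C\int\varrho|g|^3d\theta$. The Hausdorff--Young and Minkowski inequalities, together with $\sum(1+|j|)^{-3/2}<\infty$, then bound $\iint\varphi|w|_1^3$ by the right side of \eqref{c3}.

Finally, $\varrho$ is a Muckenhoupt $A_3$ weight on $\R^2$. By the weighted Calder\'on--Zygmund inequality \cite{CF}, $\iint\varrho|\nabla^2f|^3\le C\iint\varrho|f_{tt}+f_{\theta\theta}|^3$ for compactly supported $f$. Apply this to $w$ times a partition of unity at unit scale, and sum with the weight $\varphi$. This completes the proof of \eqref{c3}.
\end{proof}

We next linearize the equation at $\bar U$. In the polar frame, $r^{2-\beta}D^2(r^\beta v)$ is the matrix
$$
H[v]=\begin{pmatrix}v_{tt}+(2\beta-1)v_t+\alpha\beta v& v_{t\theta}+\alpha v_\theta\\ v_{t\theta}+\alpha v_\theta& v_{\theta\theta}+v_t+\beta v\end{pmatrix}.
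$$
Extend $\psi$ to the circle so that $\bar U=r^\beta\psi$. Then $\psi\in C^{1,1}$. Let $s={\rm sign}\,\psi={\rm sign}\sin2\theta$ and $M_0=H[\psi]$.

Let $e_1,e_2$ be unit eigenvectors of $M_0$ for its larger and smaller eigenvalue, and put $E=e_1\otimes e_1-e_2\otimes e_2$ and $A_0=I+skE$. By Lemma \ref{U}, $\tr(A_0M_0)=0$ and $c\le d(M_0)\le C$. Define
$$
\mathcal Lv=\frac{\tr(A_0H[v])}{(A_0)_{22}}=a_1v_{tt}+a_2v_{t\theta}+v_{\theta\theta}+a_3v_t+a_4v_\theta+a_5v .
$$
Thus $\mathcal L\psi=0$. The coefficients depend only on $\theta$ and have period $\pi/2$. The functions $a_1,a_3,a_5$ are even and $a_2,a_4$ are odd. In $C^1[0,\pi/2]$, the vector $(a_1,\dots,a_5)$ is within $C\eps$ of $(1,0,4,0,4)$.

Put $m=\psi\exp\int_0^\theta a_4$. This function is periodic, odd and Lipschitz, and $c\varrho\le sm\le C\varrho$. Since $m$ vanishes where the coefficients jump, $ma_1$, $ma_2$ and $ma_3$ are Lipschitz on the circle. In the Lipschitz norm they are within $C\eps$ of $\sin2\theta$, $0$ and $4\sin2\theta$ respectively.

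The operator $f\mapsto f''+a_4f'+a_5f$ annihilates $\psi$ and is symmetric for the weight $\exp\int_0^\theta a_4$. Its range is therefore orthogonal to $m$. Hence the \emph{flux}
$$
\mathcal F[v](t)=\int m\,(a_1v_t+a_2v_\theta+a_3v)\,d\theta
$$
satisfies
\begin{equation}\label{flux}
\frac d{dt}\mathcal F[v]=\int m\,\mathcal Lv\,d\theta .
\end{equation}
Let $J(v)=\int\varphi\,\mathcal F[v]\,dt$. Then $c\le J(\psi)\le C$, and $J(\psi')=0$ by parity. Integrating by parts in $\theta$ in the expression $J(v_\theta)$, we also find
\begin{equation}\label{JPi}
|J(v)-{\rm Im}\,\Pi(v)|+|J(v_\theta)+2\,{\rm Re}\,\Pi(v)|\le C\eps\iint\varphi|v|_1 .
\end{equation}

The weight $\varrho$ just fails to belong to $A_2$. The second estimate below replaces the missing weighted $L^2$ inequality, and is the main point of the proof.

\begin{lemma}\label{linear}
Let $\eps$ be small, $w\in W^{2,\infty}$, $J(w)=J(w_\theta)=0$ and $g=\mathcal Lw$. Then
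\begin{equation}\label{l32}
\av{|w|_2^3}\le C\av{|g|^3},\qquad \av{|w|_2^2}\le C\av{|g|+|g|^3}.
\end{equation}
\end{lemma}

\begin{proof}
We have $|Pw-g|\le C\eps|w|_2$, and $|\Pi(w)|\le C\eps\iint\varphi|w|_1$ by \eqref{JPi}. The first estimate follows from \eqref{c3} by absorption. For the second, put $S=\av{|g|+|g|^3}$.

\emph{Step 1: lower order terms.} Fix $t$ and let $S_t=\int\varrho(|g|+|g|^3)\,d\theta$. Split the circle into $\{\varrho>\eta\}$ and $\{\varrho\le\eta\}$, and use H\"older's inequality on the second set. This gives
$$
\|g(t)\|_{L^1_\theta}\le\frac{S_t}\eta+S_t^{1/3}\Big(\int_{\varrho\le\eta}\varrho^{-1/2}\Big)^{2/3}\le\frac{S_t}\eta+C(S_t\eta)^{1/3}.
$$
Choosing $\eta=\sqrt{S_t}$ yields $\|g(t)\|_{L^1_\theta}^2\le CS_t$.

Since the coefficients do not depend on $t$, we can write $Pw=g+g_1+\partial_tG$, with $G=(1-a_1)w_t-a_2w_\theta$ and $|g_1|+|G|\le C\eps|w|_1$. Then \eqref{c2} and absorption give
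\begin{equation}\label{H1}
\iint\varphi|w|_1^2\le CS .
\end{equation}

\emph{Step 2: traces on the axes.} We claim that
\begin{equation}\label{trace}
\int\varphi\,w_t(t,\theta_0)^2\,dt\le CS\qquad\text{for }\theta_0\in\tfrac\pi2\mathbb Z .
\end{equation}
By periodicity of the coefficients it suffices to treat $\theta_0=0$. Let $\hat w$ and $\hat g$ be the even parts of $w$ and $g$ in $\theta$. The parities of the coefficients give $\mathcal L\hat w=\hat g$. On $\theta=0$ we have $\hat w_\theta=0$ and $\hat w_t=w_t$.

Multiply the equation by $\varphi\,(1-4\theta/\pi)\,\hat w_\theta$ and integrate over $D=\R\times(0,\pi/4)$, using
$$
\hat w_{tt}\hat w_\theta=\partial_t(\hat w_t\hat w_\theta)-\tfrac12\partial_\theta(\hat w_t^2),\quad
\hat w_{t\theta}\hat w_\theta=\tfrac12\partial_t(\hat w_\theta^2),\quad
\hat w_{\theta\theta}\hat w_\theta=\tfrac12\partial_\theta(\hat w_\theta^2).
$$
The only boundary term is $\frac12a_1(0)\int\varphi\,w_t(t,0)^2dt$. Therefore
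$$
\int\varphi\,w_t(t,0)^2dt\le C\iint\varphi|w|_1^2+C\iint_D\varphi\,|\hat g|\,|\hat w_\theta| .
$$
Because $\hat w_\theta(t,0)=0$, Hardy's inequality gives
$$
\int_0^{\pi/4}\theta\,|\hat w_\theta/\theta|^3\,d\theta\le27\int_0^{\pi/4}\theta\,|\hat w_{\theta\theta}|^3\,d\theta .
$$
By H\"older's inequality and the first estimate in \eqref{l32},
$$
\iint_D\varphi\,|\hat g|\,|\hat w_\theta|\le C\av{|g|^{3/2}}^{2/3}\av{|w|_2^3}^{1/3}\le CS .
$$
Together with \eqref{H1}, this proves \eqref{trace}.

\emph{Step 3: second derivatives.} In the sense of distributions,
$$
|\nabla^2w|^2=(w_{tt}+w_{\theta\theta})^2+\partial_{tt}(w_\theta^2)-2\partial_{t\theta}(w_tw_\theta)+\partial_{\theta\theta}(w_t^2).
$$
Test this identity with $\varphi\varrho$. We have $|\varphi'|+|\varphi''|\le C\varphi$, and $\varrho''+4\varrho$ is a sum of four Dirac masses of weight $4$ at the points $\theta_0$. So \eqref{H1} and \eqref{trace} give
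$$
\av{|w|_2^2}\le C\av{(w_{tt}+w_{\theta\theta})^2}+CS .
$$
Finally $|w_{tt}+w_{\theta\theta}|\le|g|+C\eps|w|_2+C|w|_1$ and $\av{g^2}\le S$. A last absorption proves the lemma.
\end{proof}

We can now show that the averaged flux almost increases outward, provided it is measured in the right frame.

\begin{lemma}\label{mono}
Let $\eps$ be small. Let $v\in W^{2,\infty}$ satisfy $|\tr H[v]|\le k\,d(H[v])+R$, where $R\ge0$ is bounded. If $J(v)=J(\psi)$ and $J(v_\theta)=0$, then
$$
\iint\varphi\,m\,\mathcal Lv\ge-C\av{R+R^3}.
$$
\end{lemma}

\begin{proof}
Put $w=v-\psi$, $M=H[v]$, $g=\mathcal Lv=\mathcal Lw$ and $Y=\av{R+R^3}$. Lemma \ref{linear} applies to $w$. Define
$$
\Sigma=s\tr M+k\,d(M)+R\ge0,\qquad Q=d(M)-\tr(EM)\ge0 .
$$
Then
\begin{equation}\label{split}
(A_0)_{22}\,s\,g=\Sigma-kQ-R .
\end{equation}

Represent the trace-free part of $M$, in the frame $e_1,e_2$, by the complex number $Z=M_{11}-M_{22}+2iM_{12}$. Then $Q=|Z|-{\rm Re}\,Z$, and $M_0$ is represented by $Z_0=d(M_0)\ge c$. Hence
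\begin{equation}\label{Q}
Q\le\frac{|Z-Z_0|^2}{2Z_0}\le C|w|_2^2 .
\end{equation}
We also have $|\tr(A_0M)|\le2k\,d(M)+R$, so $|g|\le C(\eps+\eps|w|_2+R)$. It follows that
$$
|g|^3\le C\big(|g|+\eps^3|w|_2^3+R^3\big).
$$
By the first estimate in \eqref{l32} and absorption, $\av{|g|^3}\le C(\av{|g|}+Y)$. The second estimate, with \eqref{split} and \eqref{Q}, now gives
$$
\av{|w|_2^2}\le C\big(\av{|g|}+Y\big)\le C\big(\av\Sigma+\eps\av{|w|_2^2}+Y\big).
$$
Thus $\av{|w|_2^2}\le C(\av\Sigma+Y)$. Using \eqref{split}, \eqref{Q} and $c\varrho\le sm\le C\varrho$ once more,
$$
\iint\varphi\,m\,g\ge c\av\Sigma-C\eps\av{|w|_2^2}-CY\ge(c-C\eps)\av\Sigma-CY\ge-CY. \qedhere
$$
\end{proof}

\begin{theorem}\label{int}
There are absolute constants $\omega_0>1$ and $C$ with the following property. If $1<\omega\le\omega_0$ and $\alpha=\alpha(\omega)$, every bounded solution of \eqref{lin} in $B_1$ satisfies
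$$
\|u\|_{C^{1,\alpha}(B_{1/2})}\le C\sup_{B_1}|u| .
$$
The exponent $\alpha$ cannot be increased.
\end{theorem}

\begin{proof}
Optimality follows from Lemma \ref{U}. With the reductions made at the beginning of this section, let $v=r^{-\beta}\tilde u$. It suffices to prove $|v|_1\le C$, since this gives $|\nabla u(z)-\nabla u(0)|\le C|z|^\alpha$ in $B_{1/2}$.

The function $v$ is smooth and vanishes for $t\ge0$. It belongs to $W^{2,\infty}$ because $u$ is smooth and $\beta<2$. By \eqref{cut},
\begin{equation}\label{Hv}
|\tr H[v]|\le k\,d(H[v])+R,\qquad R=C\,{\bf 1}_{\{-\log2\le t\le0\}} .
\end{equation}
We may assume $\omega\le5/4$. As $\alpha_0(5/4)>3/4$, Theorem \ref{all} gives the preliminary bound $|v|_1\le Ce^{|t|/4}$.

Put $v^{\tau,\gamma}(t,\theta)=v(t+\tau,\theta+\gamma)$ and
$$
\Gamma(\tau)=\max_\gamma J(v^{\tau,\gamma}).
$$
The preliminary bound gives $\Gamma(0)\le C$. The function $\Gamma$ is locally Lipschitz. Let $\tau<0$ be a point of differentiability and let $\gamma$ be a maximizer. Then $J(v_\theta^{\tau,\gamma})=0$, and by \eqref{flux}
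$$
\Gamma'(\tau)=\iint\varphi\,m\,\mathcal Lv^{\tau,\gamma}.
$$
Suppose that $\kappa=\Gamma(\tau)/J(\psi)\ge1$. Lemma \ref{mono} applies to $v^{\tau,\gamma}/\kappa$, with error term $R(t+\tau)/\kappa$. On the support of this term $\varphi\le Ce^{\tau/2}$. Multiplying the conclusion by $\kappa$, we obtain
$$
\Gamma'(\tau)\ge-Ce^{\tau/2}\qquad\text{for a.e. }\tau<0\text{ with }\Gamma(\tau)\ge J(\psi).
$$
Integration gives $\Gamma(\tau)\le\max\{\Gamma(0),J(\psi)\}+C\le C$ for all $\tau\le0$.

A rotation multiplies $\Pi$ by a unimodular number, so $|\Pi(v^{\tau,\gamma})|=\max_{\gamma'}{\rm Im}\,\Pi(v^{\tau,\gamma'})$. By \eqref{JPi}, for all $\gamma$ and all $\tau\le0$,
$$
|\Pi(v^{\tau,\gamma})|\le C+C\eps\iint\varphi\,|v^{\tau,\gamma}|_1 .
$$
Moreover \eqref{Hv} implies $|Pv|\le C\eps|v|_2+R$. Estimate \eqref{c3} and absorption now yield $\av{|v^{\tau,\gamma}|_2^3}\le C$.

Add this bound for $\gamma=0$ and $\gamma=\pi/4$, and use $|\sin2\theta|+|\cos2\theta|\ge1$. We find that $v$ is bounded in $W^{2,3}$ of $\{|t-\tau|<1\}$, uniformly for $\tau\le0$. The Sobolev embedding gives $|v|_1\le C$.
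\end{proof}

\section{Some applications}

\subsection{Curved boundaries}

Conformal maps preserve the ellipticity ratio. The boundary estimate therefore extends to curved domains with no loss in the exponent.

\begin{corollary}
Let $\omega>1$ and let $\Omega\subset\R^2$ be a bounded domain of class $C^{2,\gamma}$ for some $\gamma>0$. Let $u\in W^{2,2}_{\rm loc}(\Omega)\cap C(\overline\Omega)$ solve $\tr(AD^2u)=f\in L^\infty(\Omega)$, with $I\le A\le\omega I$ and $u=0$ on $\partial\Omega$. Then
$$
\|\partial_\nu u\|_{C^{\alpha(\omega)}(\partial\Omega)}\le C(\omega,\Omega)\,\|f\|_{L^\infty}.
$$
\end{corollary}

\begin{proof}
Standard barriers give $|u|\le C\|f\|_{L^\infty}{\rm dist}(\cdot,\partial\Omega)$. The interior estimate \cite[Theorem 12.4]{GT} then gives $|\nabla u|\le C\|f\|_{L^\infty}$.

By the Kellogg--Warschawski theorem, each boundary point has a neighbourhood in $\overline\Omega$ of the form $\Phi(\overline T)$. Here $\Phi$ is a $C^2$ diffeomorphism, conformal in $T$, which maps the lower side of $T$ into $\partial\Omega$ and the origin to the given point. We have
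$$
D^2(u\circ\Phi)=D\Phi^{\sf T}D^2u\,D\Phi+O(|\nabla u|),
$$
and $D\Phi$ is a multiple of a rotation. So $u\circ\Phi$ satisfies the hypotheses of Theorem \ref{bdry}, with the same $\omega$ and with $F\le C\|f\|_{L^\infty}$.
\end{proof}

\subsection{Sharp Liouville theorems}

No sign condition is needed in the following statement.

\begin{corollary}
Let $\beta=1+\alpha(\omega)$, and let $u$ satisfy
$$
\liminf_{R\to\infty}R^{-\beta}\sup_{|z|\le R}|u|=0,
$$
the supremum being taken in the domain of $u$.
\begin{itemize}
\item[(i)] Let $\omega>1$. If $u$ solves \eqref{lin} in $\{y>0\}$ and vanishes continuously on $\{y=0\}$, then $u$ is a multiple of $y$.
\item[(ii)] Let $1<\omega\le\omega_0$. If $u$ solves \eqref{lin} in $\R^2$, then $u$ is affine.
\end{itemize}
Both conclusions fail if one only assumes $u=O(|z|^\beta)$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{bdry} to $u(Rz/2)$ and let $R\to\infty$ along a sequence realizing the lower limit. We find that $u_y(\cdot,0)$ is constant and that $u(x,y)=u_y(x,0)\,y$, which is (i). In the same way, Theorem \ref{int} shows that $\nabla u$ is constant in (ii). The function $\bar U$ proves the last assertion.
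\end{proof}

\begin{thebibliography}{99}
\bibitem{ALL} O. Alvarez, J.-M. Lasry, P.-L. Lions, \emph{Convex viscosity solutions and state constraints}, J. Math. Pures Appl. 76 (1997), 265--288.
\bibitem{AC} B. Andrews, J. Clutterbuck, \emph{Proof of the fundamental gap conjecture}, J. Amer. Math. Soc. 24 (2011), 899--916.
\bibitem{ASS} S.N. Armstrong, B. Sirakov, C.K. Smart, \emph{Singular solutions of fully nonlinear elliptic equations and applications}, Arch. Ration. Mech. Anal. 205 (2012), 345--394.
\bibitem{B} A. Baernstein II, \emph{Integral means, univalent functions and circular symmetrization}, Acta Math. 133 (1974), 139--169.
\bibitem{BK} A. Baernstein II, L.V. Kovalev, \emph{On H\"older regularity for elliptic equations of non-divergence type in the plane}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 4 (2005), 295--317.
\bibitem{CC} L.A. Caffarelli, X. Cabr\'e, \emph{Fully nonlinear elliptic equations}, Amer. Math. Soc., 1995.
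\bibitem{CF} R.R. Coifman, C. Fefferman, \emph{Weighted norm inequalities for maximal functions and singular integrals}, Studia Math. 51 (1974), 241--250.
\bibitem{CIL} M.G. Crandall, H. Ishii, P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. 27 (1992), 1--67.
\bibitem{GT} D. Gilbarg, N.S. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.
\bibitem{G} A. Guerra, \emph{On the sharp H\"older exponent in the De Giorgi--Nash--Moser theory}, arXiv:2606.28244.
\bibitem{HZ} Z. Hou, J.-F. Zhu, \emph{Improved H\"older regularity for elliptic equations of non-divergence type in the plane}, arXiv:2604.11536.
\bibitem{IL} H. Ishii, P.-L. Lions, \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations 83 (1990), 26--78.
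\bibitem{K} N.V. Krylov, \emph{Boundedly inhomogeneous elliptic and parabolic equations in a domain}, Izv. Akad. Nauk SSSR Ser. Mat. 47 (1983), 75--108.
\bibitem{L} F. Leoni, \emph{Homogeneous solutions of extremal Pucci's equations in planar cones}, arXiv:1608.02152.
\bibitem{Mi} K. Miller, \emph{Extremal barriers on cones with Phragm\'en--Lindel\"of theorems and other applications}, Ann. Mat. Pura Appl. 90 (1971), 297--329.
\bibitem{Mo} C.B. Morrey, \emph{On the solutions of quasi-linear elliptic partial differential equations}, Trans. Amer. Math. Soc. 43 (1938), 126--166.
\bibitem{N} L. Nirenberg, \emph{On nonlinear elliptic partial differential equations and H\"older continuity}, Comm. Pure Appl. Math. 6 (1953), 103--156.
\bibitem{O} J.K. Oddson, \emph{On the boundary point principle for elliptic equations in the plane}, Bull. Amer. Math. Soc. 74 (1968), 666--670.
\bibitem{PS} L.C. Piccinini, S. Spagnolo, \emph{On the H\"older continuity of solutions of second order elliptic equations in two variables}, Ann. Scuola Norm. Sup. Pisa 26 (1972), 391--402.
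\bibitem{SS} L. Silvestre, B. Sirakov, \emph{Boundary regularity for viscosity solutions of fully nonlinear elliptic equations}, Comm. Partial Differential Equations 39 (2014), 1694--1717.
\end{thebibliography}

\end{document}
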